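\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Sh}{\mathcal{S}}
\newcommand{\ww}{\mathsf{w}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\newtheorem{theo}{\textsc{Theorem}}
\newtheorem{lem}[theo]{\textsc{Lemma}}
\newtheorem{propo}[theo]{\textsc{Proposition}}
\newtheorem{cor}[theo]{\textsc{Corollary}}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Best constants for the Riesz transform on direct product manifolds and on general complete manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

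\begin{document}
\maketitle
\vspace{-1.5cm}

{\bf Abstract.} Li and Zhu proved that the Riesz transform on $\Hy^n \times M$ is of weak type $(1,1)$ under volume and heat kernel assumptions on $M$. The inequality is now known on every complete manifold, with constant $2$. We determine the best constants in the whole range $1 \le p \le 2$. On every complete Riemannian manifold, the $L^p$ norm of the Riesz transform is at most $1/(p-1)$, and the weak type $(p,p)$ inequality holds with constant $2/\Gamma(p+1)$. In each dimension $k \ge 2$ we construct a complete manifold $M$ such that all these bounds are exact on $M$, on $\Hy^n \times M$, and on every other direct product with factor $M$. In particular, the weak type $(1,1)$ constant $2$ is optimal. For $p>2$ we obtain the reverse Riesz inequality with its best constant $p-1$, and Bakry's inequality with the same constant.

\section{Introduction and main results}

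The behaviour of the Riesz transform on the $L^p$ spaces of a Riemannian manifold has been studied since the work of Strichartz \cite{S83}. This paper is about the constants in the resulting inequalities. We first fix the notation. All manifolds are connected and have no boundary. Let $N$ be a complete weighted Riemannian manifold, so that its measure $\mu_N$ has a smooth positive density with respect to the Riemannian one. The gradient $\nabla$ is a closed operator with domain $W^{1,2}(N)$, and $\Delta = -\nabla^*\nabla$ is the Laplacian. The Riesz transform $\RR = \nabla(-\Delta)^{-\frac12}$ is the contraction on $L^2$ which satisfies $\RR(-\Delta)^{\frac12} = \nabla$ and vanishes on $\ker\Delta$.

For $1 \le p < +\infty$, let $\ww_p(N), \sss_p(N) \in [0,+\infty]$ be the smallest constants such that, for all real $f \in L^p \cap L^2(N)$,
\begin{gather}
\lambda^p \, \mu_N(\{x;\ |\RR f(x)| > \lambda\}) \le \ww_p(N) \, \|f\|_p^p, \qquad \forall\, \lambda > 0, \label{defw}\\
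\|\RR f\|_p \le \sss_p(N) \, \|f\|_p. \label{defs}
\end{gather}
We write $p^* = \max\{p, p/(p-1)\}$ and $\R^+ = (0,+\infty)$, and $\Hy^n$ is the real hyperbolic space. For $p>2$, $\sss_p(N)$ may be infinite (see \cite{CD99, Li99}). Our main concern is therefore $1 \le p \le 2$, and the appendix contains two results for $p>2$.

\subsection{Known results about the weak type $(1,1)$}

Coulhon and Duong \cite{CD99} proved that $\ww_1(N) < +\infty$ under volume doubling and a Gaussian upper bound for the heat kernel. Sub-Gaussian bounds were treated in \cite{CCFR}. Li and Zhu \cite[Theorem 1]{LZ} obtained the same conclusion for the non-doubling manifolds $\Hy^n \times M$. They assume that $M$ satisfies doubling conditions, a generalized Gaussian upper bound and a weighted integral estimate for the gradient of the heat kernel.

A different method was found by Ouyang, Spector and Stockdale \cite{OSS}, who proved $\ww_1(\R^n) \le 2$ by means of an obstacle problem. Chen, Jiang, Li and Li \cite{CJLL} extended it and showed that
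\begin{equation}\label{two}
\ww_1(N) \le 2
\end{equation}
on every complete manifold. By Marcinkiewicz interpolation they obtained $\sss_p(N) \le C_p$ for $1<p\le2$, as conjectured in \cite{CD03}. Complex and Hilbert space valued functions, and other operators, are treated in \cite{Ou, BHV3}. The decomposition behind these results goes back to Br\'ezis and Strauss \cite{BS}.

\subsection{Known results about best constants}

On $\R^n$, each component of $\RR$ has the same weak type $(p,p)$ constant as the Hilbert transform for $1\le p\le2$, see \cite{BHV1,BHV2}. For $p=1$ this is Davis's constant $1.34\ldots$ On the other hand, the $L^p$ norm of the whole vector exceeds that of the Hilbert transform if $n \ge 2$ and $p \ne 2$, see \cite{DP}. The bound $\sss_p(N) \le 2(p^*-1)$ is known on $\R^n$ \cite{BW}, and under non-negative Bakry--\'Emery curvature \cite{BO}.

Burkholder \cite{Bu84} showed that the best constants for martingale transforms are $p^*-1$ for the strong type and $2/\Gamma(p+1)$ for the weak type $(p,p)$, $1 \le p\le 2$. Agazzi et al.\ \cite{A+} recently proved Iwaniec's conjecture that the Beurling--Ahlfors transform has norm $p^*-1$. They establish an integral inequality for the function $\Lambda_t$ of Section \ref{SSB}, and the Br\'ezis--Strauss decomposition is again instrumental (see the account in \cite[\S1]{BHV3}). Sharp weak type $(1,1)$ constants for second-order Riesz transforms and L\'evy multipliers are given in \cite{BHV3}. As far as we know, neither the optimality of \eqref{two} nor the value of $\sup_N \sss_p(N)$ for any $1<p<2$ has been determined.

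\subsection{Main results}

Our first result requires no geometric assumption.

\begin{theo}\label{t1}
Let $N$ be a complete weighted Riemannian manifold, for instance $\Hy^n \times M$ with $M$ an arbitrary complete manifold. Then for all $f \in L^p\cap L^2(N)$ and $\lambda>0$,
\begin{align}
\lambda^{p-2}\int_N \min\{|\RR f|,\lambda\}^2 \,\dd\mu_N &\le \frac{2}{\Gamma(p+1)}\,\|f\|_p^p, && 1\le p\le 2, \label{weak}\\
\|\RR f\|_p &\le \frac{1}{p-1}\,\|f\|_p, && 1<p\le2. \label{strong}
\end{align}
Here $f$ may be real, complex, or take values in a separable Hilbert space. In particular, $\ww_p(N) \le 2/\Gamma(p+1)$ and $\sss_p(N) \le 1/(p-1)$.
\end{theo}

The second result shows that none of these constants can be lowered, and that the range of $p$ cannot be enlarged.

\begin{theo}\label{t2}
Every non-compact manifold $M$ of dimension $k \ge 2$ carries a complete Riemannian metric with the following property. Let $\E$ be $\Hy^n$, any other complete weighted Riemannian manifold, or a point. Then
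\begin{equation}\label{exact}
\ww_p(\E\times M) = \frac{2}{\Gamma(p+1)} \quad (1\le p\le2), \qquad \sss_p(\E\times M) = \frac1{p-1} \quad (1<p\le2),
\end{equation}
and $\ww_p(\E\times M) = \sss_p(\E\times M) = +\infty$ for $p>2$. In particular, $\ww_1(\Hy^n\times M) = 2$.

Moreover, let $(M,g_0)$ be any complete Riemannian manifold of dimension $k\ge2$, compact or not, and let $U \subseteq M$ be open and non-empty. Then the same values are the suprema of $\ww_p(\E\times(M,g))$ and $\sss_p(\E\times(M,g))$ over the metrics $g$ which agree with $g_0$ outside a compact subset of $U$.
\end{theo}

\begin{remark}
No weight is put on $M$ in Theorem \ref{t2}. If $(M,g_0) = \R^k$, the metrics in its second part are bi-Lipschitz to the Euclidean one. They are therefore doubling and have two-sided Gaussian heat kernel bounds $($see \cite{SC}$)$, so they satisfy the assumptions of \cite[Theorem 1]{LZ}. Thus the constants of Theorem \ref{t1} are already optimal in the class considered there. We do not determine the constants of individual spaces such as $\R^n$ or $\Hy^n$.
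\end{remark}

For Theorem \ref{t1} we combine the Br\'ezis--Strauss decomposition with the function $\Lambda_t$. For the Beurling--Ahlfors transform, a quotient of two differential operators, this strategy is due to \cite{A+}. Here the operator $(-\Delta)^{\frac12}$ is not local, so the decomposition changes $f$ outside the exceptional set as well. Inequality \eqref{kato} below compensates exactly for this change. A related control of non-local terms is used for weak type $(1,1)$ bounds in \cite{BHV3}.

Theorem \ref{t2} rests on three observations. First, the radial Riesz transform in dimension $\gamma$ approaches the identity minus the Hardy operator as $\gamma\to0$. Second, a rapidly oscillating metric redistributes $|\RR f|^2$ while $f$ stays fixed. Third, both effects can be read from finitely many approximate eigenfunctions with compact support, so they persist in every manifold containing these supports.

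Theorem \ref{t1} is proved in Section \ref{S3}, and Theorem \ref{t2} in Sections \ref{S4} and \ref{S5}. Section \ref{S6} lists other operators to which the upper bounds apply.

\section{Preliminaries}

\subsection{An abstract form of the Riesz transform}\label{SSA}

Let $(X,\mu)$ be a $\sigma$-finite measure space, and let $V, V'$ be separable real Hilbert spaces. We consider a non-negative self-adjoint operator $A$ on $L^2(X;V)$ and a linear map $D:\Dom A\to L^2(X;V')$ such that
\begin{enumerate}[(H1)]
\item $\|\e^{-tA}f\|_1\le\|f\|_1$ for all $t>0$ and $f\in L^1\cap L^2$;
\item $\|Du\|_2\le\|Au\|_2$ for all $u\in\Dom A$;
\item $Du=0$ a.e.\ on $\{u=0\}$, for all $u\in\Dom A$.
\end{enumerate}
By (H2) there is a unique contraction $T$ on $L^2$ with $TA=D$ and $T=0$ on $\ker A$. For $\delta>0$ the pair $(A+\delta,D)$ also satisfies (H1)--(H3), and the spectral theorem gives
\begin{equation}\label{shift}
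D(A+\delta)^{-1}f = TA(A+\delta)^{-1}f\longrightarrow Tf \quad\text{in } L^2, \text{ as } \delta\to0.
\end{equation}

The Riesz transform corresponds to $A=(-\Delta)^{\frac12}$ and $D=\nabla$. Both act componentwise, and the tangent bundle is trivialized by a measurable orthonormal frame. By subordination, $\e^{-tA}$ is an average of heat operators, which gives (H1). Property (H2) is an equality, and (H3) is a standard property of Sobolev functions.

\subsection{Some facts about Burkholder's function}\label{SSB}

For $t>0$ and $x,y\ge0$, set
\[
\Lambda_t(x,y) = 2tx-t^2+\big((t-x)_+^2-y^2\big)_+ =
\begin{cases} x^2-y^2 & \text{if } x+y\le t,\\ 2tx-t^2 & \text{if } x+y>t.\end{cases}
\]
This function comes from the work of Burkholder and of \v{S}ver\'ak; see \cite{BM}. The two formulas show that
\begin{enumerate}[(a)]
\item $\Lambda_t(x,y)\ge 2tx-t^2$ always, and $\Lambda_t(x,y)\ge x^2-y^2$ if $x\le t$;
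\item $|\Lambda_t(x,y)-\Lambda_t(x',y)|\le 2t\,|x-x'|$;
\item $0\le\Lambda_t(x,y)-\Lambda_t(x,y')\le y'^2-y^2$ if $y\le y'$;
\item $|\Lambda_t(x,y)|\le(x+y)^2$, and $\Lambda_t(x,y)=t^2\Lambda_1(x/t,y/t)$.
\end{enumerate}
The next two lemmas are instances of the integration method from martingale theory (see \cite{BM,Os}).

\begin{lem}\label{lw}
For $1\le p<2$ there is a probability measure $\nu$ on $[0,+\infty)$ such that
\[
\int \Lambda_{1+s}(x,y)\,\dd\nu(s)\le\frac{2x^p}{\Gamma(p+1)}-\min\{y,1\}^2, \qquad \forall\, x,y\ge0.
\]
\end{lem}

\begin{proof}
By (c), $\Lambda_t(x,y)+\min\{y,1\}^2\le\Lambda_t(x,1)+1$. So it suffices to find $\nu$ for which $\Phi(x):=1+\int\Lambda_{1+s}(x,1)\,\dd\nu(s)$ equals $2x^p/\Gamma(p+1)$. For $p=1$, take the unit mass at $0$. For $1<p<2$, put
\[
G(x)=\frac1{\Gamma(p-1)}\int_0^\infty \e^{-s}(x+s)^{p-2}\,\dd s .
\]
This function decreases continuously from $G(0)=1$ to $0$, and $G-G'=x^{p-2}/\Gamma(p-1)$. Take $\dd\nu=-G'(s)\,\dd s$. The derivative of $\Lambda_{1+s}(x,1)$ in $x$ is $2x$ for $x<s$ and $2(1+s)$ for $x>s$. Hence
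\[
\Phi'(x)=2xG(x)-2\int_0^x(1+s)G'(s)\,\dd s=2\int_0^x(G-G')\,\dd s=\frac{2x^{p-1}}{\Gamma(p)}.
\]
Since $\Phi(0)=0$, the lemma follows.
\end{proof}

\begin{lem}\label{ls}
For $1<p<2$ and $x,y\ge0$, we have $\int_0^\infty|\Lambda_t(x,y)|\,t^{p-3}\,\dd t\le C_p(x+y)^p$ and
\[
\frac{p^{3-p}(2-p)}2\int_0^\infty\Lambda_t(x,y)\,t^{p-3}\,\dd t
= p^{2-p}(x+y)^{p-1}\Big(\frac x{p-1}-y\Big)\le\Big(\frac x{p-1}\Big)^p-y^p .
\]
\end{lem}

\begin{proof}
The first bound and the identity follow by splitting the integral at $t=x+y$. The last inequality is Burkholder's \cite{Bu88}, and we recall its proof. By homogeneity let $x=1-y$, and let $F(y)$ be the right side minus the left side. Then $F(1/p)=F'(1/p)=0$, and
\[
F''(y)=p(p-1)\big[(p-1)^{-p}(1-y)^{p-2}-y^{p-2}\big]
\]
is increasing on $(0,1)$ and positive at $1/p$. So there is $y_0<1/p$ such that $F$ is convex, hence non-negative, on $[y_0,1]$, and concave on $[0,y_0]$. It remains to check that $F(0)\ge0$, that is, $(p-1)^{p-1}p^{2-p}\le1$. By the weighted arithmetic-geometric mean inequality, this product is at most $(p-1)^2+(2-p)p=1$.
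\end{proof}

\subsection{Approximate eigenfunctions}

If $B$ is a closed densely defined operator between Hilbert spaces, then
\begin{equation}\label{dirac}
\DD(\psi,Y)=(B^*Y,\,B\psi), \qquad \psi\in\Dom B,\ Y\in\Dom B^*,
\end{equation}
is self-adjoint, and $\DD^2=B^*B\oplus BB^*$. This gives an estimate for $\RR$ whose right side is purely local.

\begin{lem}\label{lq}
Let $\psi\in W^{1,2}(N)$, let $Y$ be a smooth vector field with compact support, and let $\lambda>0$. Then, with $\dv=-\nabla^*$,
\[
\|\RR\psi-Y\|_2\le\frac2\lambda\Big(\|\nabla\psi-\lambda Y\|_2+\|\dv Y+\lambda\psi\|_2\Big).
\]
\end{lem}

\begin{proof}
Take $B=\nabla$ and $Z=(\psi,Y)$. We have $\sgn(\DD)Z=\lim_{\delta\to0}\DD(|\DD|+\delta)^{-1}Z$, so by \eqref{shift} the second component of $\sgn(\DD)Z$ is $\RR\psi$. Since $|\sgn s-1|\le2|s-\lambda|/\lambda$ on $\R$, the spectral theorem gives $\|\sgn(\DD)Z-Z\|_2\le2\lambda^{-1}\|(\DD-\lambda)Z\|_2$.
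\end{proof}

\subsection{The Hardy operator}

For a function $h$ on $\R^+$, put
\[
\Sh h(s)=h(s)-\frac1s\int_0^sh(\tau)\,\dd\tau .
\]
By Hardy's inequality, $\Sh$ is bounded on $L^p(\R^+)$ for $p>1$. This operator also describes the Beurling--Ahlfors transform on radial functions, see \cite{BJ}. We need three computations. First,
\begin{equation}\label{step}
\Sh\one_{(0,c)}(s)=-\frac cs\,\one_{(c,\infty)}(s), \qquad c>0.
\end{equation}
Second, the function $h_0(s)=\max\{\log(1/s),0\}$ satisfies
\begin{equation}\label{log}
\|h_0\|_p^p=\Gamma(p+1), \qquad |\Sh h_0(s)|=\min\{1,1/s\}.
\end{equation}
Third, if $h(s)=s^{-z}\one_{(0,1)}(s)$ with $0<z<1/p$, then $\Sh h=-\frac z{1-z}h$ on $(0,1)$. Let $\mathcal Q$ be the countable set of non-zero rational linear combinations of the $\one_{(0,c)}$ with $c$ rational. It is dense in $L^p(\R^+)$, so letting $z\to1/p$ we get
\begin{equation}\label{hardy}
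\sup_{h\in\mathcal Q}\frac{\|\Sh h\|_p}{\|h\|_p}\ge\frac1{p-1}, \qquad 1<p\le2.
\end{equation}

\section{Proof of Theorem \ref{t1}: the upper bounds}\label{S3}

We work in the setting of Section \ref{SSA}.

\subsection{The decomposition}

The following is a version of the Br\'ezis--Strauss decomposition; compare \cite{BS,OSS,CJLL,Ou,BHV3}. We include a proof because we need \eqref{kato}, and because the appendix uses semigroups on differential forms.

\begin{lem}\label{ld}
Assume $(H1)$ and $A\ge\delta>0$. Every $f\in L^2$ can be written as $f=Au+g$, with $u\in\Dom A$ and $g\in L^2$, in such a way that $\Omega=\{u\ne0\}$ has finite measure, $|g|\le1$ on $X$, $|g|=1$ on $\Omega$, and
\begin{equation}\label{kato}
\int_{X\setminus\Omega}|f-g|\,\dd\mu\le\int_\Omega(|f|-1)\,\dd\mu .
\end{equation}
\end{lem}

\begin{proof}
For $\varepsilon>0$, let $\pi_\varepsilon$ be the nearest point projection of $V$ onto the closed ball of radius $\varepsilon$ centered at $0$. The map $I-\pi_\varepsilon$ is $1$-Lipschitz. Hence
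\[
u\longmapsto(I+\varepsilon A)^{-1}\big(\varepsilon f+u-\pi_\varepsilon(u)\big)
\]
has Lipschitz constant at most $(1+\varepsilon\delta)^{-1}$ on $L^2$. Its fixed point $u_\varepsilon\in\Dom A$ satisfies
\[
Au_\varepsilon+g_\varepsilon=f, \qquad g_\varepsilon:=\varepsilon^{-1}\pi_\varepsilon(u_\varepsilon), \qquad |g_\varepsilon|\le1 .
\]
The function $w=u_\varepsilon-\varepsilon g_\varepsilon$ vanishes outside $\{|u_\varepsilon|>\varepsilon\}$, so it is in $L^1$. Also $w\cdot g_\varepsilon=|w|$. Therefore, by (H1),
\[
\langle(I-\e^{-tA})u_\varepsilon,g_\varepsilon\rangle
=\varepsilon\langle(I-\e^{-tA})g_\varepsilon,g_\varepsilon\rangle+\|w\|_1-\langle\e^{-tA}w,g_\varepsilon\rangle\ge0 .
\]
Dividing by $t$ and letting $t\to0$ gives $\langle Au_\varepsilon,g_\varepsilon\rangle\ge0$, and so $\|g_\varepsilon\|_2\le\|f\|_2$.

Along some sequence $\varepsilon\to0$, $g_\varepsilon$ converges weakly in $L^2$ to a function $g$ with $|g|\le1$. Then $u_\varepsilon$ converges weakly to $u=A^{-1}(f-g)$. Note that $u_\varepsilon\cdot g_\varepsilon\ge(|u_\varepsilon|-\varepsilon)_+$. For any set $F$ of finite measure, weak lower semicontinuity gives
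\[
\int_F|u|\,\dd\mu\le\liminf\,\langle u_\varepsilon,g_\varepsilon\rangle
=\liminf\Big(\langle A^{-1}f,g_\varepsilon\rangle-\|A^{-\frac12}g_\varepsilon\|_2^2\Big)\le\langle u,g\rangle .
\]
Thus $\|u\|_1\le\langle u,g\rangle<+\infty$. As $|g|\le1$, this forces $g=u/|u|$ a.e.\ on $\Omega$. In particular $\mu(\Omega)\le\|g\|_2^2$.

To prove \eqref{kato}, take $F\subseteq\{Au\ne0\}\setminus\Omega$ of finite measure. Let $\sigma=g$ on $\Omega$, $\sigma=-Au/|Au|$ on $F$, and $\sigma=0$ elsewhere. Then $\sigma\in L^2$ and $|\sigma|\le1$, so (H1) gives
\[
\langle(I-\e^{-tA})u,\sigma\rangle=\|u\|_1-\langle\e^{-tA}u,\sigma\rangle\ge0 .
\]
It follows that $\langle Au,\sigma\rangle\ge0$. Since $Au=f-g$, this reads
\[
\int_F|f-g|\,\dd\mu\le\int_\Omega(f-g)\cdot g\,\dd\mu\le\int_\Omega(|f|-1)\,\dd\mu .
\]
Taking the supremum over $F$ completes the proof.
\end{proof}

\subsection{The basic inequality and its consequences}

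Theorem \ref{t1} is the case $A=(-\Delta)^{\frac12}$, $D=\nabla$ of the next result.

\begin{theo}\label{t3}
Assume $(H1)$--$(H3)$. Then
\begin{equation}\label{basic}
\int_X\Lambda_t(|f|,|Tf|)\,\dd\mu\ge0, \qquad \forall\, f\in L^2(X;V),\ t>0 .
\end{equation}
Consequently, $T$ satisfies \eqref{weak} and \eqref{strong}.
\end{theo}

\begin{proof}
By (d), the integral converges absolutely and we may take $t=1$. By (c) and \eqref{shift}, we may also assume that $A\ge\delta>0$. Decompose $f$ by Lemma \ref{ld}. Then $Tf=Du+Tg$, so $Tf=Tg$ a.e.\ outside $\Omega$ by (H3). Properties (a) and (b) give
\[
\Lambda_1(|f|,|Tf|)\ge
\begin{cases}
|g|^2+2(|f|-1) & \text{on } \Omega,\\
|g|^2-|Tg|^2-2|f-g| & \text{on } X\setminus\Omega .
\end{cases}
\]
We integrate and use \eqref{kato}, obtaining
\[
\int_X\Lambda_1(|f|,|Tf|)\,\dd\mu\ge\|g\|_2^2-\int_{X\setminus\Omega}|Tg|^2\,\dd\mu\ge0 .
\]

For $p=2$, \eqref{weak} and \eqref{strong} hold because $T$ is a contraction. Let $1\le p<2$. We integrate \eqref{basic}, with $t=1+s$, against the measure $\nu$ of Lemma \ref{lw}; Fubini's theorem applies by (d). This gives \eqref{weak} for $\lambda=1$, hence for all $\lambda$ by homogeneity.

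Now let $1<p<2$ and $f\in L^1\cap L^2$. By \eqref{weak} with exponent $1$, $|Tf|$ belongs to $L^{1,\infty}\cap L^2\subseteq L^p$. So Lemma \ref{ls} allows us to integrate \eqref{basic} against $t^{p-3}\,\dd t$ and to exchange the integrals. The result is \eqref{strong}. It extends to $f\in L^p\cap L^2$ by density and Fatou's lemma.
\end{proof}

\section{One-dimensional models}\label{S4}

In this section all functions are real, norms are those of $L^2(\R^+,\dd s)$, and a prime denotes $\dd/\dd s$. A \emph{triple} $(\psi,\phi,\lambda)$ consists of $\psi\in L^2\cap W^{1,2}_{\rm loc}(\R^+)$, $\phi\in C_0^\infty(\R^+)$ and $\lambda>0$. For a smooth function $b>0$ on $\R^+$, we define the error
\[
\mathrm{E}_b(\psi,\phi,\lambda)=\lambda^{-1}\big(\|b\psi'-\lambda\phi\|+\|(b\phi)'+\lambda\psi\|\big).
\]
Up to the factor $2$, this is the right side in Lemma \ref{lq} for the metric $b^{-2}\dd s^2$ and the measure $\dd s$.

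\subsection{Letting the dimension tend to zero}

\begin{lem}\label{lb}
Let $h\in L^2(\R^+)$ and $\eta>0$. There are a smooth function $a>0$ and finitely many triples $(\psi_i,\phi_i,\lambda_i)$ such that
\[
\Big\|h-\sum_i\psi_i\Big\|+\Big\|\Sh h-\sum_i\phi_i\Big\|+\sum_i\mathrm{E}_a(\psi_i,\phi_i,\lambda_i)<\eta .
\]
\end{lem}

\begin{proof}
For $0<\gamma<1$, put $r=s^{1/\gamma}$ and $a=\dd s/\dd r=\gamma r^{\gamma-1}$. Then
\[
a\psi'=\partial_r\psi, \qquad (a\phi)'=\partial_r\phi+\frac{\gamma-1}r\,\phi .
\]
Let $B$ be the adjoint of the operator $\phi\mapsto-(a\phi)'$ defined on $C_0^\infty(\R^+)$. Thus $B\psi=a\psi'$, with domain $\{\psi\in L^2\cap W^{1,2}_{\rm loc};\ a\psi'\in L^2\}$, and $C_0^\infty(\R^+)$ is a core for $B^*$. Let $\DD_\gamma$ be the operator \eqref{dirac}, and let $\mathcal P_\gamma$ be its spectral subspace for $(0,+\infty)$.

For $y>0$, consider the Poisson kernel in dimension $\gamma$ and its conjugate (cf.\ \cite{MS}):
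\[
Z_y=(P_y,Q_y)=(y^2+r^2)^{-\frac{\gamma+1}2}\,(y,-r).
\]
We have $|Z_y|=(y^2+r^2)^{-\gamma/2}\le\min\{y^{-\gamma},1/s\}$. So $Z_y\in L^2$, and $\|Z_y\|\to0$ as $y\to+\infty$. Moreover,
\[
|\partial_rZ_y|+|\partial_yZ_y|+|Q_y|/r\le C\,|Z_y|/y .
\]
Hence $P_y\in\Dom B$, and $y\mapsto Z_y$ is differentiable in $L^2$. Multiplying $Q_y$ by cut-off functions whose $r$-derivatives are bounded by $C/r$, we see by dominated convergence that $Q_y\in\Dom B^*$. Differentiation gives
\[
\partial_yP_y=\partial_rQ_y+\frac{\gamma-1}r\,Q_y, \qquad \partial_yQ_y=-\partial_rP_y,
\]
that is, $\partial_yZ_y=-\DD_\gamma Z_y$. With $\Pi=\one_{(-\infty,0]}(\DD_\gamma)$ we get
\[
\partial_y\|\Pi Z_y\|^2=-2\langle\DD_\gamma\Pi Z_y,\Pi Z_y\rangle\ge0 .
\]
Since $\|\Pi Z_y\|\to0$ at infinity, $\Pi Z_y=0$. Thus $Z_y\in\mathcal P_\gamma$.

Fix $c>0$ and take $y=c^{1/\gamma}$. With $\tau=r/y=(s/c)^{1/\gamma}$,
\[
c\,Z_y=(1+\tau^2)^{-\frac{\gamma+1}2}\,(1,-\tau).
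\]
As $\gamma\to0$, this tends to $(1,0)$ for $s<c$ and to $(0,-c/s)$ for $s>c$. It is dominated by $\min\{1,c/s\}$. By \eqref{step}, it converges in $L^2$ to $(\one_{(0,c)},\Sh\one_{(0,c)})$. By linearity, density and the boundedness of $\Sh$, the distance from $(h,\Sh h)$ to $\mathcal P_\gamma$ tends to $0$ as $\gamma\to0$.

We can therefore fix $\gamma$, numbers $0<\alpha<\beta$, and $Z$ in the range of $\one_{(\alpha,\beta]}(\DD_\gamma)$ with $\|Z-(h,\Sh h)\|<\eta/4$. Divide $(\alpha,\beta]$ into $\ell$ equal intervals with right endpoints $\lambda_i$, and let $Z=\sum_iZ^i$ be the corresponding orthogonal decomposition. Then
\[
\sum_i\lambda_i^{-1}\|(\DD_\gamma-\lambda_i)Z^i\|\le\frac{\beta-\alpha}{\alpha\ell}\sum_i\|Z^i\|\le\frac{\beta-\alpha}{\alpha\sqrt\ell}\,\|Z\|<\frac\eta4
\]
for large $\ell$. Let $\psi_i$ be the first component of $Z^i$. Let $\phi_i\in C_0^\infty(\R^+)$ be sufficiently close to the second component in the graph norm of $B^*$. These triples have the required property.
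\end{proof}

\subsection{Oscillation and truncation}

A \emph{datum} is a pair $(h,\rho)$, where $h\in L^2(\R^+)$ and $\rho:[0,+\infty)\to[1,+\infty)$ is bounded and continuous. We associate with it the functions
\begin{equation}\label{xi}
\xi_j(s)=\begin{cases}\rho(s) & \text{if } js-\lfloor js\rfloor<1/\rho(s),\\ 0 & \text{otherwise,}\end{cases}\qquad j\ge1 .
\end{equation}
The means of $\xi_j$ over the intervals $[m/j,(m+1)/j]$ tend to $1$, uniformly on bounded sets. Hence $\xi_j\to1$ in the weak-$*$ topology of $L^\infty(\R^+)$. If $\rho\equiv1$, then $\xi_j\equiv1$.

\begin{lem}\label{lo}
Let $(h,\rho)$ be a datum. For each $j$ there are a smooth function $b_j>0$ and finitely many triples $(\psi_i,\phi_i,\lambda_i)$, depending on $j$, such that the $\psi_i$ have compact support in $\R^+$ and
\[
\varepsilon_j:=\Big\|h-\sum_i\psi_i\Big\|+\Big\|\sqrt{\xi_j}\,\Sh h-\sum_i\phi_i\Big\|+\sum_i\mathrm{E}_{b_j}(\psi_i,\phi_i,\lambda_i)+\sum_i\frac{\|\psi_i\|}{\lambda_i}\longrightarrow0 .
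\]
\end{lem}

\begin{proof}
We make two reductions. Multiplying $b_j$ and all the $\lambda_i$ by the same large constant does not change the errors $\mathrm{E}_{b_j}$. So we may ignore the last sum. Next, let $K=1+\sup\rho$, and choose smooth functions $0<\tilde\xi_j\le K$ with $\|\tilde\xi_j-\xi_j\|_{L^1}\le1/j$. They also tend to $1$ in the weak-$*$ sense, and
\[
\big\|(\tilde\xi_j^{1/2}-\xi_j^{1/2})\,\Sh h\big\|^2\le\int_0^\infty|\tilde\xi_j-\xi_j|\,|\Sh h|^2\,\dd s\longrightarrow0 .
\]
So we may assume that $\xi_j$ is smooth and that $0<\xi_j\le K$.

Fix $\eta>0$. It suffices to make the first three terms of $\varepsilon_j$ add up to at most $(\sqrt K+3)\eta$, for every large $j$. Take $a$ and $(\psi_i,\phi_i,\lambda_i)$ from Lemma \ref{lb}. Let $J\subset\R^+$ be a compact interval containing the supports of the $\phi_i$. Choose $\zeta\in C_0^\infty(\R^+)$ with $0\le\zeta\le1$, $\zeta=1$ near $J$, and $\|(1-\zeta)h\|<\eta$. As in one-dimensional homogenization, put
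\[
\psi_{i,j}(s)=\psi_i(s)+\int_1^s(\xi_j-1)\,\psi_i'\,\dd\tau, \qquad\text{so that}\quad \psi_{i,j}'=\xi_j\psi_i' .
\]
As $j\to\infty$, $\psi_{i,j}\to\psi_i$ pointwise, and boundedly on compact subsets of $\R^+$.

Let $\theta$ be smooth, with $0<\theta\le1$ and $\theta=1$ on $J$. Define
\[
b=\theta\,a\,\xi_j^{-1/2}, \qquad \tilde\psi_i=\zeta\,\psi_{i,j}, \qquad \tilde\phi_i=\xi_j^{1/2}\,\phi_i .
\]
Then $b\tilde\phi_i=a\phi_i$, and
\begin{align*}
b\tilde\psi_i'-\lambda_i\tilde\phi_i&=\theta\,\zeta\,\xi_j^{1/2}\,(a\psi_i'-\lambda_i\phi_i)+\theta\,a\,\xi_j^{-1/2}\,\zeta'\,\psi_{i,j},\\
(b\tilde\phi_i)'+\lambda_i\tilde\psi_i&=\zeta\,\big((a\phi_i)'+\lambda_i\psi_i\big)+\lambda_i\,\zeta\,(\psi_{i,j}-\psi_i).
\end{align*}
So for $b_j=b$ and the triples $(\tilde\psi_i,\tilde\phi_i,\lambda_i)$, the sum of the first three terms of $\varepsilon_j$ is at most
\[
(\sqrt K+1)\,\eta+2\sum_i\|\zeta\,(\psi_{i,j}-\psi_i)\|+\sum_i\lambda_i^{-1}\big\|\theta\,a\,\xi_j^{-1/2}\,\zeta'\,\psi_{i,j}\big\| .
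\]
The middle term is less than $\eta$ for all large $j$, and it does not involve $\theta$. The support of $\zeta'$ is compact and disjoint from $J$. For each $j$ we can therefore take $\theta$ so small on it that the last term is less than $\eta$.
\end{proof}

\section{Proof of Theorem \ref{t2}: the lower bounds}\label{S5}

\subsection{The Riesz transform on a tube}

Let $(\Sigma,g_\Sigma)$ be the round sphere of dimension $k-1$ and volume $1$, and fix a datum $(h,\rho)$. With $b_j$ from Lemma \ref{lo}, we equip $\R^+\times\Sigma$ with the metric
\[
g_j=b_j(s)^{-2}\,\dd s^2+b_j(s)^{\frac2{k-1}}\,g_\Sigma .
\]
Its Riemannian measure is $\dd s\otimes\dd\mu_\Sigma$, and $\nn=b_j\partial_s$ is a unit vector field. For functions of $s$ alone,
\begin{equation}\label{tube}
\nabla\psi=b_j\psi'\,\nn, \qquad \dv(\phi\,\nn)=(b_j\phi)' .
\end{equation}
Choose an open interval $I_j$, relatively compact in $\R^+$, which contains $[1/j,j]$ and the supports of all the $\psi_i$ and $\phi_i$ belonging to the index $j$. We call $\Theta_j=(I_j\times\Sigma,g_j)$ the \emph{$j$-th tube} of the datum.

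\begin{propo}\label{pt}
For each $j$, let $M_j$ be a complete manifold which contains $\Theta_j$ as an open Riemannian submanifold. Let $\E$ be as in Theorem \ref{t2}, and let $O\subseteq\E$ have finite positive measure. Define
\[
f_j=h(s), \qquad F_j=\sqrt{\xi_j(s)}\;\Sh h(s)\,\nn \qquad\text{on } O\times\Theta_j,
\]
and extend both by zero to $\E\times M_j$. Then $\|\RR f_j-F_j\|_{L^2(\E\times M_j)}\to0$.
\end{propo}

\begin{proof}
Let $\chi\in C_0^\infty(\E)$. By \eqref{tube}, on $\E\times M_j$ we have
\begin{align*}
\nabla(\chi\psi_i)-\lambda_i\,\chi\phi_i\,\nn&=\chi\,(b_j\psi_i'-\lambda_i\phi_i)\,\nn+\psi_i\,\nabla\chi,\\
\dv(\chi\phi_i\,\nn)+\lambda_i\,\chi\psi_i&=\chi\,\big((b_j\phi_i)'+\lambda_i\psi_i\big).
\end{align*}
Lemma \ref{lq} then gives
\[
\sum_i\|\RR(\chi\psi_i)-\chi\phi_i\,\nn\|_2\le2\varepsilon_j\,(\|\chi\|_2+\|\nabla\chi\|_2).
\]
Since $\RR$ is a contraction on $L^2$, we may replace $\sum\psi_i$ by $h\one_{I_j}$, then $\sum\phi_i$ by $\sqrt{\xi_j}\,(\Sh h)\one_{I_j}$, and finally $\chi$ by $\one_O$. We obtain
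\[
\|\RR f_j-F_j\|_2\le3\varepsilon_j\,(\|\chi\|_2+\|\nabla\chi\|_2)+\|\chi-\one_O\|_2\,\big(\|h\|_2+\|\rho\|_\infty^{1/2}\|\Sh h\|_2\big).
\]
Let $j\to\infty$, and then let $\chi\to\one_O$ in $L^2(\E)$.
\end{proof}

\subsection{Choice of the data}

We keep the notation of Proposition \ref{pt}. Note that $\|f_j\|_p^p\le\mu_\E(O)\,\|h\|_p^p$.

First take $h\in\mathcal Q$ and $\rho\equiv1$, and let $1<p\le2$. Fix a compact interval $I\subset\R^+$. For large $j$, the set $O\times I\times\Sigma$ lies in $O\times\Theta_j$, and its measure is finite and independent of $j$. By H\"older's inequality, the $L^p$ norm of $\RR f_j-F_j$ on this set tends to $0$. Hence $\liminf\|\RR f_j\|_p^p\ge\mu_\E(O)\int_I|\Sh h|^p\,\dd s$. As $I$ is arbitrary,
\begin{equation}\label{low1}
\liminf_{j\to\infty}\,\sss_p(\E\times M_j)\ge\frac{\|\Sh h\|_p}{\|h\|_p} .
\end{equation}

Next take $h=h_0$ and any $1\le p<+\infty$. Suppose that $\sqrt\rho\,|\Sh h_0|$ equals a constant $\lambda$ on an interval $(0,L)$. By \eqref{xi}, $|F_j|=\lambda$ on a set of measure
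\[
\mu_\E(O)\int_{(0,L)\cap I_j}\frac{\xi_j}\rho\,\dd s\longrightarrow\mu_\E(O)\int_0^L\frac{\dd s}\rho .
\]
Let $0<\lambda'<\lambda$. By Proposition \ref{pt} and Chebyshev's inequality, the part of this set on which $|\RR f_j|\le\lambda'$ has measure tending to $0$. Using \eqref{log} and letting $\lambda'\to\lambda$, we get
\[
\liminf_{j\to\infty}\,\ww_p(\E\times M_j)\ge\frac{\lambda^p}{\Gamma(p+1)}\int_0^L\frac{\dd s}\rho .
\]
For an integer $m\ge2$ we use two choices of $\rho$. The choice $\rho(s)=\min\{\max\{1,s^2\},m^2\}$ allows $\lambda=1$ and $L=m$, and gives
\begin{equation}\label{low2}
\liminf_{j\to\infty}\,\ww_p(\E\times M_j)\ge\frac{2-1/m}{\Gamma(p+1)} .
\end{equation}
The choice $\rho\equiv m^2$ allows $\lambda=m$ and $L=1$, and gives
\begin{equation}\label{low3}
\liminf_{j\to\infty}\,\ww_p(\E\times M_j)\ge\frac{m^{p-2}}{\Gamma(p+1)} .
\end{equation}

\subsection{Construction of the metrics}\label{SSC}

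Let $\mathcal T$ be the family of all tubes of all the data just used. It is countable, and it depends neither on $\E$ nor on $p$.

A tube $\Theta_j$ can be inserted in any non-empty open subset $U$ of a $k$-dimensional manifold $(M,g_0)$. Indeed, shrinking $U$, identify it with $\R^k$, and identify $\R^k\setminus\{0\}$ with $\R^+\times\Sigma$ by polar coordinates. Take $\omega\in C_0^\infty(\R^+)$ with $0\le\omega\le1$ and $\omega=1$ on $I_j$. The metric $\omega(s)g_j+(1-\omega(s))g_0$ contains $\Theta_j$ and agrees with $g_0$ outside a compact subset of $U$. It is complete if $g_0$ is.

Now let the tube range over $\mathcal T$. The lower bounds in the second part of Theorem \ref{t2} follow from \eqref{hardy} and \eqref{low1}--\eqref{low3}, together with $\sss_p^p\ge\ww_p$. The matching upper bounds are given by Theorem \ref{t1}.

If $M$ is non-compact, choose a complete metric $g_0$ and a sequence of points $x_i$ at mutual $g_0$-distance at least $3$. Insert the $i$-th member of $\mathcal T$ in the $g_0$-ball $B(x_i,1)$. These balls form a locally finite family, so we obtain a smooth metric $g$.

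To see that $g$ is complete, consider a curve which eventually leaves every compact set. If it meets only finitely many of the balls, it eventually stays where $g=g_0$. Otherwise it crosses infinitely many of the disjoint shells $B(x_i,3/2)\setminus B(x_i,1)$, on which $g=g_0$. In both cases its $g$-length is infinite.

We may therefore take $M_j=(M,g)$ for all $j$ and all the data. This proves \eqref{exact} and the assertion for $p>2$. \qed

\section{Some generalizations}\label{S6}

Theorem \ref{t3} uses neither completeness nor smoothness. Let $D$ be a closed densely defined operator on $L^2(X)$ which satisfies (H3), and suppose that $\e^{-tD^*D}$ is sub-Markovian. This is the setting of \cite[\S5]{CJLL}. Then $A=(D^*D)^{\frac12}$ satisfies (H1) by subordination, and (H2) is an equality. In particular we have the following.

\begin{cor}
Inequalities \eqref{weak} and \eqref{strong} hold for
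\begin{enumerate}[(i)]
\item the Riesz transform of the Dirichlet or the Neumann Laplacian on any open subset of a weighted Riemannian manifold;
\item the operator $(\nabla,\sqrt q)\,(-\Delta+q)^{-\frac12}$, where $0\le q\in L^1_{\rm loc}(N)$ and the sum is taken in the sense of forms;
\item the horizontal Riesz transform of a sub-Laplacian with a smooth positive weight, taken with its Friedrichs extension.
\end{enumerate}
\end{cor}

\section{Appendix: two results for $p>2$}

By Theorem \ref{t2}, no bound for $\RR$ survives for $p>2$ in general. The reverse inequality does hold, and we can give its best constant.

\begin{cor}
Let $2\le p<+\infty$. On every complete weighted Riemannian manifold $N$,
\[
\|(-\Delta)^{\frac12}u\|_p\le(p-1)\,\|\nabla u\|_p, \qquad \forall\, u\in C_0^\infty(N).
\]
On the manifold $(M,g)$ constructed in Section \ref{SSC}, the constant $p-1$ cannot be lowered.
\end{cor}

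\begin{proof}
Let $p'=p/(p-1)$, so that $1/(p'-1)=p-1$. As $\RR$ is isometric on $(\ker\Delta)^\perp$ and vanishes on $\ker\Delta$, we have $\langle(-\Delta)^{\frac12}u,f\rangle=\langle\nabla u,\RR f\rangle$ for $f\in L^2$. The inequality follows from \eqref{strong} with exponent $p'$.

Suppose that it holds on $(M,g)$ with a constant $C$. Take the datum $(h,1)$ with $h\in\mathcal Q$, let $\E$ be a point, and let $\varphi\in C_0^\infty(\R^+)$. For large $j$ the support of $\varphi$ lies in $I_j$. In the chart containing $\Theta_j$, put $u_j(s)=-\int_s^\infty\varphi/b_j$. This function is constant near the origin and has compact support. So it extends to an element of $C_0^\infty(M)$, and $\nabla u_j=\varphi\,\nn$. By Proposition \ref{pt},
\[
\int_0^\infty\varphi\,\Sh h\,\dd s=\lim_{j\to\infty}\langle\nabla u_j,\RR f_j\rangle=\lim_{j\to\infty}\langle(-\Delta)^{\frac12}u_j,f_j\rangle\le C\,\|\varphi\|_p\,\|h\|_{p'} .
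\]
Hence $\|\Sh h\|_{p'}\le C\|h\|_{p'}$, and \eqref{hardy} gives $C\ge p-1$.
\end{proof}

Under a lower curvature bound, Bakry \cite{B87} proved that a shifted Riesz transform is bounded for all $1<p<+\infty$. The constant $12(p^*-1)$ was obtained in \cite{CaD}, and $2(p^*-1)$ in \cite{BO} for non-negative curvature. Theorem \ref{t3} improves both. We do not claim that the resulting constant is optimal in this class.

\begin{theo}
Let $N$ be complete, with $\dd\mu_N=\e^{-v}\,\dd\mathrm{vol}$ and $\mathrm{Ric}+\mathrm{Hess}\,v\ge-\kappa$ for some $\kappa\ge0$. Then
\[
\|\nabla(\kappa-\Delta)^{-\frac12}f\|_p\le(p^*-1)\,\|f\|_p, \qquad \forall\, f\in C_0^\infty(N),\ 1<p<+\infty .
\]
\end{theo}

\begin{proof}
For $p\le2$, apply Theorem \ref{t3} to $A=(\kappa-\Delta)^{\frac12}$ and $D=\dd$. Denote the resulting operator by $T$.

For $p>2$, let $\Box=\dd\dd^*+\dd^*\dd$ be the weighted Hodge Laplacian on $1$-forms. We use three facts from \cite{B87}. The operator $\Box$ is essentially self-adjoint on smooth compactly supported forms, and
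\[
|\e^{-t\Box}\alpha|\le\e^{\kappa t}\,\e^{t\Delta}|\alpha|, \qquad \dd\,\e^{t\Delta}f=\e^{-t\Box}\,\dd f \qquad (\alpha\in L^2,\ f\in C_0^\infty(N)).
\]
Put $A_1=(\kappa+\Box)^{\frac12}$ and $D_1=\dd^*$. The pointwise bound and subordination give (H1). Property (H2) follows from
\[
\|A_1\alpha\|_2^2=\kappa\|\alpha\|_2^2+\|\dd\alpha\|_2^2+\|\dd^*\alpha\|_2^2 .
\]
Bochner's formula gives $\|\nabla\alpha\|_2\le\|A_1\alpha\|_2$. So $\Dom A_1\subseteq W^{1,2}_{\rm loc}$, and (H3) holds. By Theorem \ref{t3}, the associated operator $T_1$ has norm at most $p-1$ on $L^{p'}$.

By subordination, $x\mapsto(\sqrt{\kappa+x}+\delta)^{-1}$ is the Laplace transform of a finite measure. Since $\dd$ is closed, it follows that $\dd(A+\delta)^{-1}f=(A_1+\delta)^{-1}\dd f$. We pair this with $\alpha\in L^{p'}\cap L^2$ and use \eqref{shift}. This gives
\[
|\langle Tf,\alpha\rangle|=|\langle f,T_1\alpha\rangle|\le(p-1)\,\|f\|_p\,\|\alpha\|_{p'} ,
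\]
and the theorem follows by duality.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A+} A. Agazzi, K. Astala, R. Ba\~nuelos et al., Sharp higher integrability theory, Part I: The $L^p$-norm of the Beurling--Ahlfors transform, arXiv:2609.28311.

\bibitem{BM} A. Baernstein II, S. Montgomery-Smith, Some conjectures about integral means of $\partial f$ and $\bar\partial f$, in \emph{Complex Analysis and Differential Equations} (Uppsala, 1997), Uppsala Univ., 1999, 92--109.

\bibitem{B87} D. Bakry, \'Etude des transformations de Riesz dans les vari\'et\'es riemanniennes \`a courbure de Ricci minor\'ee, \emph{S\'eminaire de Probabilit\'es XXI}, Lecture Notes in Math. 1247, Springer, 1987, 137--172.

\bibitem{BHV1} R. Ba\~nuelos, M. Hormozi, A. Volberg, On the sharp weak-type inequality for Riesz transforms, arXiv:2611.11788.

\bibitem{BHV2} R. Ba\~nuelos, M. Hormozi, A. Volberg, Weak-type $(p,p)$ inequalities for Riesz transforms, arXiv:2611.19539.

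\bibitem{BHV3} R. Ba\~nuelos, M. Hormozi, A. Volberg, The Br\'ezis--Strauss decomposition and its applications, arXiv:2612.06870.

\bibitem{BJ} R. Ba\~nuelos, P. Janakiraman, On the weak-type constant of the Beurling--Ahlfors transform, \emph{Michigan Math. J.} 58 (2009), 459--477.

\bibitem{BO} R. Ba\~nuelos, A. Os\c{e}kowski, Sharp martingale inequalities and applications to Riesz transforms on manifolds, Lie groups and Gauss space, \emph{J. Funct. Anal.} 269 (2015), 1652--1713.

\bibitem{BW} R. Ba\~nuelos, G. Wang, Sharp inequalities for martingales with applications to the Beurling--Ahlfors and Riesz transforms, \emph{Duke Math. J.} 80 (1995), 575--600.

\bibitem{BS} H. Br\'ezis, W. A. Strauss, Semi-linear second-order elliptic equations in $L^1$, \emph{J. Math. Soc. Japan} 25 (1973), 565--590.

\bibitem{Bu84} D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, \emph{Ann. Probab.} 12 (1984), 647--702.

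\bibitem{Bu88} D. L. Burkholder, Sharp inequalities for martingales and stochastic integrals, \emph{Ast\'erisque} 157--158 (1988), 75--94.

\bibitem{CaD} A. Carbonaro, O. Dragi\v{c}evi\'c, Bellman function and linear dimension-free estimates in a theorem of Bakry, \emph{J. Funct. Anal.} 265 (2013), 1085--1104.

\bibitem{CCFR} L. Chen, T. Coulhon, J. Feneuil, E. Russ, Riesz transform for $1\le p\le2$ without Gaussian heat kernel bound, \emph{J. Geom. Anal.} 27 (2017), 1489--1514.

\bibitem{CJLL} R. Chen, R. Jiang, B. Li, H.-Q. Li, The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds, arXiv:2609.23503.

\bibitem{CD99} T. Coulhon, X. T. Duong, Riesz transforms for $1\le p\le2$, \emph{Trans. Amer. Math. Soc.} 351 (1999), 1151--1169.

\bibitem{CD03} T. Coulhon, X. T. Duong, Riesz transform and related inequalities on noncompact Riemannian manifolds, \emph{Comm. Pure Appl. Math.} 56 (2003), 1728--1751.

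\bibitem{DP} K. Domelevo, S. Petermichl, On the norm of the vector Riesz transform, arXiv:2612.35445.

\bibitem{Li99} H.-Q. Li, La transformation de Riesz sur les vari\'et\'es coniques, \emph{J. Funct. Anal.} 168 (1999), 145--238.

\bibitem{LZ} H.-Q. Li, J.-X. Zhu, Weak type $(1,1)$ of Riesz transform on some direct product manifolds with exponential volume growth, arXiv preprint, April 2023.

\bibitem{MS} B. Muckenhoupt, E. M. Stein, Classical expansions and their relation to conjugate harmonic functions, \emph{Trans. Amer. Math. Soc.} 118 (1965), 17--92.

\bibitem{Os} A. Os\c{e}kowski, \emph{Sharp Martingale and Semimartingale Inequalities}, Birkh\"auser, 2012.

\bibitem{Ou} E. M. Ouhabaz, Weak type $(1,1)$ estimates for Riesz transforms of elliptic operators and magnetic Schr\"odinger operators, arXiv:2610.19469.

\bibitem{OSS} Y. Ouyang, D. Spector, C. B. Stockdale, A dimension-free weak-type $(1,1)$ bound for the vector Riesz transform on $\R^n$, arXiv:2608.18068.

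\bibitem{SC} L. Saloff-Coste, \emph{Aspects of Sobolev-Type Inequalities}, Cambridge University Press, 2002.

\bibitem{S83} R. S. Strichartz, Analysis of the Laplacian on the complete Riemannian manifold, \emph{J. Funct. Anal.} 52 (1983), 48--79.

\end{thebibliography}

\end{document}
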